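\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dpin}{\Delta_{\mathrm{pin}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}

\title{The Pinned Distance Problem over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be a field of odd characteristic whose algebraic elements form a finite field $\F_q$, such as $\F_q(t)$ or $\F_q((t))$. We prove that any $N$ points of $\F^2$, not all on an isotropic line, include a point at $q^{-1}N\exp(-O(\sqrt{\log N}))$ or more distinct distances from the others. This is the weak form of Erd\H{o}s's pinned distance conjecture for these fields, and the factor $q^{-1}$ is necessary. Over an arbitrary field of odd characteristic, we show that a set can have far fewer than $N$ pinned distances only if it contains a similar copy of a finite-field configuration with many isosceles triangles. The problem over finite fields themselves remains open.
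\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s \cite{E46} asked how few distances $N$ points in $\R^2$ can determine. Guth and Katz \cite{GK} proved the nearly optimal lower bound $cN/\log N$. Erd\H{o}s \cite{E75} also conjectured that about as many distances are already seen from a single point of the set. For this pinned problem, incidence geometry reached the exponent $0.8641\ldots$ of Katz and Tardos \cite{KT}. The weak form of the conjecture, with lower bound $N^{1-o(1)}$, was recently established in a preprint of OpenAI \cite{OAI}.

Both questions make sense over a field $\F$ of odd characteristic $p$. For $x,y\in\F^2$ and a finite set $A\subset\F^2$, put
\[
d(x,y)=(x_1-y_1)^2+(x_2-y_2)^2,
\]
\[
\Delta(A;a)=|\{d(a,x):x\in A\}|,\qquad \Dpin(A)=\max_{a\in A}\Delta(A;a).
\]
All distances along an \emph{isotropic line}, one of slope $\pm\sqrt{-1}$, vanish. Sets contained in such a line must therefore be excluded.

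Bourgain, Katz and Tao \cite{BKT} were the first to beat the elementary bound $\Dpin(A)\gg|A|^{1/2}$ in prime fields. Stevens and de Zeeuw \cite{SdZ} obtained the exponent $8/15$, and Lund and Petridis \cite{LP} obtained $20/37$. Murphy, Petridis, Pham, Rudnev and Stevens \cite{MPPRS} proved that $\Dpin(A)\gg|A|^{2/3}$ in any field when $|A|\le p^{4/3}$. They also showed that $\Dpin(A)\gg p$ for $A\subseteq\F_p^2$ with $|A|\ge p^{5/4}$.

Since then, Lewko \cite{Lew} and Miao and Xie \cite{MX} have proved a Szemer\'edi--Trotter theorem in characteristic $p$. Pham, Shen, Tran and Xue \cite{PSTX} have used it to show that a set with $|A|\le p$ determines $\gg|A|/\log^2|A|$ distances. Their bound is not pinned.

The general-field distance bounds above all require $A$ to be small in terms of $p$. They give nothing for large sets in a fixed field such as $\F_3(t)$. For fields having a valuation with finite residue field, there are incidence theorems without this restriction, due to Bays and Martin \cite{BM} and Tartarotti \cite{Tar}. We know of no earlier pinned bound with exponent close to $1$ in any infinite field of positive characteristic.

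Here we prove $\Dpin(A)\ge|A|^{1-o(1)}$ over every local or global field of odd characteristic, with no restriction on $|A|$. In a general field of odd characteristic, we show that any failure of this bound is caused by a part of $A$ lying in a finite plane. We fall short of the full problem posed in \cite{MPPRS}: our method uses valuations, a finite field has none, and we improve neither of the exponents $2/3$ and $5/4$ over $\F_p$.

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $|X|\le CY$. The letter $C$ always denotes an absolute constant, independent of $\F$ and $p$.

\section{Results and discussion of techniques}

\subsection{Main results}

Let $\F_0$ be the subfield of elements of $\F$ that are algebraic over $\F_p$. Our first result concerns the case in which $\F_0$ is finite. This includes all finitely generated fields and all local fields of odd characteristic.

\begin{thm}[Pinned distances over function fields]\label{thm:main}
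Let $\F$ have odd characteristic, with $\F_0=\F_q$. Let $A\subset\F^2$ be a set of $N\ge2$ points, not contained in an isotropic line. Then
\[
\Dpin(A)\ge \frac{N}{q}\,e^{-C\sqrt{\log N}}.
\]
Moreover, suppose no isotropic line contains more than $M\ge1$ points of $A$. Then for every $D\ge1$, at most $4M+qDe^{C\sqrt{\log N}}$ points $a\in A$ satisfy $\Delta(A;a)\le D$.
\end{thm}

Thus, if $q$ is fixed and $M=o(N)$, almost every point of $A$ determines $N^{1-o(1)}$ distances.

The bound is sharp in both $N$ and $q$, apart from the exponential factor. Indeed, let $V\subset\F_q[t]$ consist of the polynomials of degree less than $m$. Then $A=V\times V$ has $N=q^{2m}$ points and at most $q^{2m-1}=N/q$ distances.

For general $\F$ we need a definition. A \emph{similarity} is a map
\[
x\mapsto\begin{pmatrix}r&-s\\ s&r\end{pmatrix}x+b,
\qquad r,s\in\F,\quad r^2+s^2\neq0,\quad b\in\F^2.
\]
It multiplies all distances by $r^2+s^2$. Call a finite set $B\subset\F^2$ \emph{constant} if some similarity maps it into $\F_0^2$, and hence into the plane over a finite subfield.

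\begin{thm}[Pinned distances over $\F$]\label{thm:general}
Let $\F$ be any field of odd characteristic $p$. Let $A\subset\F^2$ be a set of $N\ge2$ points, not contained in an isotropic line, and let $W$ be the largest size of a constant subset of $A$. Then
\[
\Dpin(A)\ge NW^{-1}e^{-C\sqrt{\log N}}.
\]
If $W<p^{4/3}$, the factor $W^{-1}$ may be replaced by $W^{-1/3}$.
\end{thm}

For $W=N<p^{4/3}$ this returns the exponent $2/3$ of \cite{MPPRS}. The exponent increases to $1$ as $\log W/\log N$ decreases to $0$.

\subsection{Discussion of techniques}

Both theorems follow from a comparison between the pinned distances of $A$ and the isosceles triangles in its constant subsets. For a finite set $B\subset\F^2$ put
\begin{align*}
\N(B)&=|\{(a,x)\in B^2: d(a,x)\ne0\}|,\\
\D(B)&=\sum_{a\in B}|\{d(a,x):x\in B\}\setminus\{0\}|,\\
\T(B)&=|\{(a,x,y)\in B^3: d(a,x)=d(a,y)\neq0,\ x\ne y\}|.
\end{align*}

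\begin{thm}\label{thm:structure}
Let $\F$ have odd characteristic, and let $A\subset\F^2$ have $N\ge2$ points. There is a non-empty constant set $B\subseteq A$ such that
\[
\D(A)\ \ge\ e^{-C\sqrt{\log N}}\,\frac{\N(A)}{1+\T(B)/|B|^2}.
\]
\end{thm}

Any finite configuration can be specialised to one over a finite field. Theorem~\ref{thm:structure} says something different: a subset of $A$ itself, with no specialisation, lies in a finite plane and accounts for the shortage of distances. Any future bound for isosceles triangles over finite fields can be inserted directly.

The proof uses no incidence theorem. The distance factors as $u_1u_2$, where $u_1,u_2$ are differences of isotropic coordinates. Suppose that $x$ is close to the pin $a$ in one coordinate at some place $v$. Then $v(d(a,x))$ is unusually large, and this is a property of the whole circle through $x$ centred at $a$.

By the product formula, a circle can have this property at only a limited number of places. By the same formula, a typical pair $(a,x)$ is close at a comparable number of places. Comparing the two counts yields a $v$-adic cluster of points whose circles are almost as rich as those of $A$.

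The cluster is useful only if it is much smaller than $A$. We show that rich circles are nearly equidistributed among the large clusters, and that this prevents large clusters from accounting for all the closeness. The descent to smaller clusters stops only when the circles are poor or all ratios of differences are constants.

To our knowledge, the idea of studying pinned distances through this factorisation, the product formula and nested partitions at all places is due to \cite{OAI}, in characteristic zero. We claim no credit for it. The equidistribution estimate, Lemma~\ref{lem:variance}, is a form of Gallagher's larger sieve \cite{Gal}. The proof below is self-contained. In positive characteristic the descent really can stop at a rich configuration, and identifying that configuration gives Theorem~\ref{thm:structure} and the sharp dependence on $q$.

\section{Preliminaries}

\subsection{Isotropic coordinates}

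Fix an algebraic closure of $\F$, and let $k$ be the algebraic closure of $\F_p$ inside it. With $\mathrm i=\sqrt{-1}\in k$, put $z_1(x)=x_1+\mathrm ix_2$ and $z_2(x)=x_1-\mathrm ix_2$. Then
\begin{equation}\label{eq:factor}
d(a,x)=(z_1(x)-z_1(a))(z_2(x)-z_2(a)).
\end{equation}
The isotropic lines are the fibres of $z_1$ and $z_2$. Two consequences of \eqref{eq:factor} will be used repeatedly.
\begin{itemize}
\item A point off an isotropic line has pairwise distinct distances to the points of that line.
\item If $d(a,x)=d(a,y)\ne0$ and $x\ne y$, then $d(x,y)\ne0$.
\end{itemize}

If $d(a,b)\ne0$, there is a similarity taking $a$ to $(0,0)$ and $b$ to $(1,0)$. It sends $x$ to the point with isotropic coordinates
\begin{equation}\label{eq:ratio}
\frac{z_i(x)-z_i(a)}{z_i(b)-z_i(a)},\qquad i=1,2.
\end{equation}
Since $k\cap\F=\F_0$, a set is constant if these ratios lie in $k$ for all of its points $x$.

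\subsection{The product formula}\label{sec:places}

Given a finite set $A$, let $K$ be the field generated over $k$ by the coordinates of its points. It is the function field of a normal projective variety over $k$, which we fix together with a projective embedding. A \emph{place} $v$ is the valuation $K^*\to\Z$ attached to a prime divisor, and $\deg v>0$ is the degree of that divisor.

For $z\in K^*$, only finitely many $v(z)$ are non-zero, and
\begin{equation}\label{eq:product}
\sum_v\deg v\cdot v(z)=0;
\end{equation}
see \cite[\S1.4]{BG}. If $v(z)=0$ for every $v$, then $z$ is regular on a projective variety, so $z\in k$. When $K=k$ there are no places and all sums over $v$ are empty.

\subsection{Flags and circles}

A \emph{flag} of $B$ is a pair $(a,x)\in B^2$ with $d(a,x)\neq0$. A \emph{circle} of $B$ is a non-empty set $\gamma=\{x\in B:d(a,x)=r\}$ with $a\in B$ and $r\ne0$, regarded together with its centre $a$. Thus $B$ has $\N(B)$ flags and $\D(B)$ circles.

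Each flag $(a,x)$ determines a circle, whose size we denote by $n=n(a,x)$. Define
\[
\Phi(B)=\sum_\gamma|\gamma|^{1/2}=\sum_{\text{flags}}n(a,x)^{-1/2},
\qquad \psi(B)=\frac{\Phi(B)}{\N(B)},
\]
the latter only when $\N(B)>0$. The Cauchy--Schwarz inequality and Jensen's inequality give, respectively,
\begin{equation}\label{eq:psi}
\D(B)\ge\psi(B)^2\N(B),\qquad \psi(B)^{-2}\le1+\frac{\T(B)}{\N(B)}.
\end{equation}

\subsection{Minimal sets}

Call $A$ \emph{minimal} if $\N(A)>0$ and $\psi(B)\ge\psi(A)$ for all $B\subseteq A$ with $\N(B)>0$. With $N=|A|$, we write $\E$ for the uniform average over $A$ or $A^2$, and
\[
\E^*F=\frac1{N^2}\sum_{\text{flags }(a,x)}F(a,x).
\]
The square root in the definition of $\Phi$ is chosen to make the next lemma work.

\begin{lem}\label{lem:minimal}
Let $A$ be minimal, and put $\psi=\psi(A)$.
\begin{enumerate}
\item For every $\phi:A\to[0,\infty)$,
\[
\E^*\big[(\phi(a)+\phi(x))\,n^{-1/2}\big]\le4\psi\,\E\phi.
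\]
\item An isotropic line contains at most $3\psi N$ points of $A$. Hence each point of $A$ is at distance zero from at most $6\psi N$ points of $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Delete a point $y$. This destroys at most $2N$ flags, so minimality gives $\Phi(A)-\Phi(A\setminus\{y\})\le2\psi N$. The circles centred at $y$ disappear, and each circle through $y$ loses one point. Since $\sqrt n-\sqrt{n-1}\ge\frac12n^{-1/2}$, we obtain
\[
\sum_x n(y,x)^{-1/2}+\frac12\sum_a n(a,y)^{-1/2}\le2\psi N,
\]
where both sums run over flags. Multiplying by $2\phi(y)$ and summing over $y$ proves (1).

In particular, at most $2\psi N$ circles are centred at any point. Suppose an isotropic line contains $m$ points of $A$. Since $\N(A)>0$, some point of $A$ is off the line, and it is the centre of at least $m-1$ circles. As $\psi\ge N^{-1/2}\geq N^{-1}$, we get $m\le3\psi N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}

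The main step is the following descent.

\begin{prop}\label{prop:descent}
There is an absolute constant $C_0\ge100$ with the following property. Let $J\ge C_0$, and let $A$ be minimal with $\psi(A)\le1/(C_0J)$. Then either $A$ is constant, or it has a subset $B$ with
\[
\N(B)>0,\qquad |B|\le|A|/J,\qquad\psi(B)\le C_0\psi(A).
\]
\end{prop}

Until Section~\ref{sec:conclusion3}, let $A$ and $J$ satisfy the hypotheses of the proposition. Write $N=|A|$ and $\psi=\psi(A)$, and let $\mu$ be the uniform probability measure on $A$. Implied constants do not depend on $C_0$ or $J$.

\subsection{Cells}

Fix a place $v$ and a coordinate $i\in\{1,2\}$. A \emph{ball of level} $m\in\Z$ is an equivalence class in $A$ for the relation $v(z_i(x)-z_i(y))\ge m$. Call a ball \emph{heavy} if its measure exceeds $1/2$, and \emph{light} otherwise.

At very low levels, $A$ is a single ball. At very high levels, the balls are the fibres of $z_i$, which are light by Lemma~\ref{lem:minimal}. Hence there is a largest level $m_0=m_{v,i}$ having a heavy ball. For each $m\le m_0$ there is exactly one heavy ball $U_m$, and $U_m\subseteq U_{m-1}$.

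The \emph{cells at} $(v,i)$ are the light balls together with the non-empty sets $A\setminus U_m$ for $m\le m_0$. We call the latter \emph{outer} cells. Every cell has measure at most $1/2$. Cells are labelled by their place, coordinate, level and type, so the same subset of $A$ may occur many times. A cell $Q$ at $(v,i)$ has \emph{weight} $w(Q)=\deg v$.

Let $\rho_{v,i}(x)$ be the number of outer cells at $(v,i)$ that contain $x$. Let $\lambda_{v,i}(x,y)$ be the number of cells at $(v,i)$ that contain both $x$ and $y$. The outer cells are nested, so
\begin{equation}\label{eq:min}
\lambda_{v,i}(x,y)\ge\min\big(\rho_{v,i}(x),\rho_{v,i}(y)\big).
\end{equation}

The cells at $(v,i)$ form a rooted tree. To see this, give $A\setminus U_m$ the \emph{depth} $m_0-m+1$. The function $\rho_{v,i}$ takes a single value $s$ on any light ball, and if the ball has level $m$ we give it depth $m-m_0+2s$.

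A point $x$ with $\rho_{v,i}(x)=s$ lies in the outer cells of depths $1,\dots,s$. It also lies in one light ball at each level $m>m_0-s$, and these have depths $s+1,s+2,\dots$. Therefore the cells of each depth $j\ge1$ partition $A$, and each partition refines the previous one.

\begin{lem}\label{lem:local}
If $z_i(x)\ne z_i(y)$, then
\[
v(z_i(x)-z_i(y))=m_{v,i}+\lambda_{v,i}(x,y)-\rho_{v,i}(x)-\rho_{v,i}(y).
\]
\end{lem}

\begin{proof}
The left side equals $m_0$, plus the number of levels $m>m_0$ at which $x,y$ share a ball, minus the number of levels $m\le m_0$ at which they do not. Above level $m_0$ all balls are light. At a level $m\le m_0$, the indicator that $x,y$ lie in different balls is
\[
\one[x\notin U_m]+\one[y\notin U_m]-\one[x,y\notin U_m]-\one[x,y\text{ share a light ball of level }m].
\]
Summing over the levels proves the lemma.
\end{proof}

\subsection{Heights}

Put $\lambda_v=\lambda_{v,1}+\lambda_{v,2}$ and $\rho_v=\rho_{v,1}+\rho_{v,2}$. For flags $(x,y)$ and points $x$, define
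\[
\Lambda(x,y)=\sum_v\deg v\cdot\lambda_v(x,y),\qquad h(x)=\sum_v\deg v\cdot\rho_v(x).
\]
At all but finitely many places, every non-zero difference of coordinates is a unit. At such a place $m_{v,i}=0$, there are no outer cells, and all cells are fibres of $z_i$. The sums above are therefore finite.

Lemma~\ref{lem:local} and the product formula \eqref{eq:product} give
\begin{equation}\label{eq:additive}
\Lambda(x,y)=\eta(x)+\eta(y)\qquad\text{for every flag }(x,y),
\end{equation}
where $\eta(x)=h(x)-\frac12\sum_v\deg v\,(m_{v,1}+m_{v,2})$.

For a flag $(a,x)$, define
\[
\alpha_v(a,x)=\lambda_v(a,x)-\rho_v(x).
\]
By \eqref{eq:factor} and Lemma~\ref{lem:local},
\begin{equation}\label{eq:alpha}
\alpha_v(a,x)=v(d(a,x))+\rho_v(a)-m_{v,1}-m_{v,2}.
\end{equation}
So \emph{$\alpha_v$ depends only on the circle $\gamma$ of the flag}, and we also write it as $\alpha_v(\gamma)$.

All estimates will be measured against the quantity
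\[
S=\E^*\Lambda(a,x)=2\,\E^*\eta(x).
\]

\begin{lem}\label{lem:heights}
We have $\E|\eta|\ll S$ and $\E h\ll S$. If $S=0$, then $A$ is constant.
\end{lem}

\begin{proof}
Since $\Lambda\ge0$, two points at which $\eta$ is negative cannot form a flag. By Lemma~\ref{lem:minimal} there are at most $6\psi N$ such points. Hence every $x$ forms a flag with at least $N/2$ points $y$ satisfying $\eta(y)\ge0$.

Write $\eta^+=\max(\eta,0)$. If $\eta(x)\ge0$, then $\Lambda(x,y)\ge\eta(x)$ for these $y$, so $\E\eta^+\le2S$. If $\eta(x)<0$, then $|\eta(x)|\le\eta(y)$ for these $y$, so $|\eta(x)|\le2\E\eta^+$. Thus $\E|\eta|\le6S$.

Next let $x,y,y'$ be distinct points of a circle centred at $a$. They have the same value of $\alpha_v$, so
\[
\rho_v(x)\le\lambda_v(a,x)+\min\big(\rho_v(x),\rho_v(y),\rho_v(y')\big).
\]
Two of the three points satisfy $\rho_{v,i}\ge\rho_v/2$ for the same $i$. By \eqref{eq:min}, the minimum is at most twice the value of $\lambda_v$ on that pair. Summing over places gives
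\[
h(x)\le\Lambda(a,x)+2\Lambda(x,y)+2\Lambda(x,y')+2\Lambda(y,y').
\]
Order each circle of size at least $3$ cyclically, and take $y,y'$ to be the two points following $x$. Then \eqref{eq:additive} yields
\[
\E^*\big[h(x)\one_{n\ge3}\big]\le14\,\E|\eta|.
\]
By Lemma~\ref{lem:minimal}, we have $\E^*[h(x)\one_{n\le2}]\le6\psi\,\E h$ and $\E^*h(x)\ge(1-6\psi)\E h$. It follows that $\E h\ll S$.

Finally, suppose $S=0$. Then $h=0$, and $\Lambda=0$ on all flags. By Lemma~\ref{lem:local}, the value $v(z_i(x)-z_i(y))$ is the same for all flags $(x,y)$. Hence the ratio of the $z_i$-differences of any two flags lies in $k$. Fix a flag $(a,b)$. For each $x\in A$, some $y$ forms a flag with both $a$ and $x$. The ratios \eqref{eq:ratio} therefore lie in $k$, and $A$ is constant.
\end{proof}

From now on we assume $S>0$.

\subsection{Descent to a small cell}

Call a cell \emph{small} if its measure is at most $1/J$, and \emph{large} otherwise. Split $\lambda_v=\lambda_v^{\rm s}+\lambda_v^{\rm l}$ and $\Lambda=\Lambda^{\rm s}+\Lambda^{\rm l}$ accordingly, and put
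\[
S_1=\E^*\Lambda^{\rm s}(a,x)=\frac1{N^2}\sum_{Q\text{ small}}w(Q)\,\N(Q).
\]

\begin{claim}\label{claim}
If $C_0$ is sufficiently large, then $S_1\gg S$.
\end{claim}

The claim is proved in Section~\ref{sec:claim}. We first use it to finish the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
For a small cell $Q$ at $(v,i)$ of depth $j$, let
\[
Q'=\{x\in Q:\rho_v(x)\le j/2\}.
\]
We compare the weighted sums of $\N(Q')$ and $\Phi(Q')$ over the small cells. Only finitely many terms in either sum are non-zero.

For the first sum, note that
\[
\N(Q)-\N(Q')\le2|Q|\,|Q\setminus Q'|\le\frac{2N}{J}|Q\setminus Q'|.
\]
A point $x$ lies in one cell of each depth in each coordinate. So it belongs to $Q\setminus Q'$ for at most $4\rho_v(x)$ cells $Q$ at the place $v$. Hence
\begin{equation}\label{eq:lower}
\sum_{Q\text{ small}}w(Q)\,\N(Q')\ge N^2\Big(S_1-\frac{8\,\E h}{J}\Big)\gg N^2S,
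\end{equation}
by Claim~\ref{claim} and Lemma~\ref{lem:heights}, provided $C_0$ is large enough.

For the second sum, every circle of $Q'$ has the form $\gamma\cap Q'$, where $\gamma$ is a circle of $A$ with centre $a\in Q'$. Taking $x\in\gamma\cap Q'$, we find
\[
\alpha_v(\gamma)=\lambda_v(a,x)-\rho_v(x)\ge j/2.
\]
The cell $Q$ is determined by $a$, $v$, $i$ and $j$. So a given circle $\gamma$ contributes to at most $4\max(\alpha_v(\gamma),0)$ cells at $v$. This number is at most $4\lambda_v(a,y)$ for \emph{every} $y\in\gamma$. Each contribution is at most $|\gamma|^{1/2}$. Averaging over $y\in\gamma$, we obtain
\begin{equation}\label{eq:upper}
\sum_{Q\text{ small}}w(Q)\,\Phi(Q')\le4N^2\,\E^*\big[\Lambda(a,x)\,n^{-1/2}\big]\ll\psi N^2S.
\end{equation}
The last step uses \eqref{eq:additive} and Lemmas~\ref{lem:minimal} and~\ref{lem:heights}.

By \eqref{eq:lower} and \eqref{eq:upper}, some small cell $Q$ has $\N(Q')>0$ and $\psi(Q')\ll\psi$. Since $|Q'|\le N/J$, we may take $B=Q'$.
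\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:structure}}\label{sec:conclusion3}

Now let $A$ be any set of $N\ge2$ points. We may assume $\N(A)>0$. Put
\[
\varepsilon=(\log N)^{-1/2},\qquad J=(2C_0)^{1+1/\varepsilon}.
\]
Among the sets $B\subseteq A$ with $\N(B)>0$, choose one minimising $\psi(B)|B|^\varepsilon$. Then $B$ is minimal, and
\[
\psi(A)\ge N^{-\varepsilon}\psi(B)=e^{-\sqrt{\log N}}\psi(B).
\]

If $\psi(B)>1/(C_0J)$, then $\psi(A)^2\ge e^{-C\sqrt{\log N}}$. The theorem follows from \eqref{eq:psi}, with a single point as the constant set.

Otherwise Proposition~\ref{prop:descent} applies to $B$. Its second alternative would contradict the choice of $B$, because $C_0J^{-\varepsilon}<1$. Hence $B$ is constant. Lemma~\ref{lem:minimal} gives $\N(B)\ge|B|^2/2$, and so \eqref{eq:psi} yields
\[
\frac{\D(A)}{\N(A)}\ge\psi(A)^2\ge\frac{e^{-2\sqrt{\log N}}}{1+2\T(B)/|B|^2}.
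\]
This proves Theorem~\ref{thm:structure}, subject to Claim~\ref{claim}. \qed

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}

Suppose some isotropic line contains at least $N/4$ points of $A$. Then a point of $A$ off that line determines at least $N/4$ distances, which suffices for both lower bounds on $\Dpin(A)$.

Otherwise $\N(A)\ge N^2/2$. Since $\D(A)\le N\Dpin(A)$, Theorem~\ref{thm:structure} provides a constant set $B\subseteq A$ with
\begin{equation}\label{eq:final}
\Dpin(A)\ge\frac{Ne^{-C\sqrt{\log N}}}{1+\T(B)/|B|^2}.
\end{equation}

For Theorem~\ref{thm:general}, the trivial estimate $\T(B)\le|B|^3$ gives the first assertion. For the second we use \cite[Theorem~4]{MPPRS}. It states that if $|B|<p^{4/3}$, then the number of triples $(a,x,y)\in B^3$ with $d(a,x)=d(a,y)$ and $d(x,y)\neq0$ is $O(|B|^{7/3})$. Every triple counted by $\T(B)$ is of this kind, so $\T(B)/|B|^2\ll W^{1/3}$.

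For Theorem~\ref{thm:main}, a circle of non-zero radius in $\F_q^2$ has at most $q+1$ points. Hence every constant set satisfies $\T(B)\le q|B|^2$, and \eqref{eq:final} gives the first assertion.

For the second assertion, let $P=\{a\in A:\Delta(A;a)\le D\}$ and suppose $|P|>4M$. Then $\N(P)\ge|P|^2/2$. Applying Theorem~\ref{thm:structure} to $P$, we get
\[
D|P|\ge\D(P)\ge\frac{|P|^2}{2(q+1)}\,e^{-C\sqrt{\log N}}.
\]
This is the required bound on $|P|$, after enlarging $C$. \qed

\section{Proof of Claim~\ref{claim}}\label{sec:claim}

We return to the setting of Proposition~\ref{prop:descent}. The plan is to show that, if $S_1$ were much smaller than $S$, then $\alpha_v(a,x)$ would be nearly independent of $x$. A positivity argument will show that this is impossible.

Fibres of $z_i$ have measure at most $3\psi\le1/J$, so there are only finitely many large cells. Define
\[
S_0=\sum_{Q\text{ large}}w(Q)\mu(Q)^2,\qquad b(x)=\sum_{Q\text{ large}}w(Q)\one_Q(x).
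\]
Then $\E b\le JS_0$. The function $\Lambda^{\rm l}$ makes sense on all of $A^2$. It has mean $S_0$, and $\Lambda^{\rm l}(a,x)\le b(a)$. By Lemma~\ref{lem:minimal},
\[
(1-6\psi J)S_0\le\E^*\Lambda^{\rm l}\le S_0.
\]
Consequently
\begin{equation}\label{eq:S0}
S_0\le2S,\qquad S\le S_0+S_1.
\end{equation}
All error terms below will be controlled by
\[
R=S_1+\psi JS.
\]

\subsection{Equidistribution of circles}

Consider a flag $(a,x)$ whose circle $\gamma$ has $n$ points. Let $\mu_\gamma$ be the uniform probability measure on $\gamma$, and put
\[
\pi_\gamma(Q)=\mu_\gamma(Q)^2-\frac{\mu_\gamma(Q)}{n}.
\]
This is the probability that two independent uniform points of $\gamma$ are distinct and both lie in $Q$. Define
\begin{align*}
V_0&=\E^*\sum_{Q\text{ large}}w(Q)\big(\mu_\gamma(Q)-\mu(Q)\big)^2,\\
V_1&=\E^*\sum_{Q\text{ small}}w(Q)\,\pi_\gamma(Q).
\end{align*}
Both quantities are non-negative. Note that for any function $F$ of the circle, including its centre,
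\[
\E^*[F(\gamma)\mu_\gamma(Q)]=\E^*[F(\gamma)\one_Q(x)].
\]

\begin{lem}\label{lem:variance}
We have $V_0+V_1\ll R$.
\end{lem}

\begin{proof}
Distinct points of a circle form a flag. So \eqref{eq:additive} gives
\[
\sum_Qw(Q)\pi_\gamma(Q)=\frac1{n^2}\sum_{\substack{y,y'\in\gamma\\ y\neq y'}}\Lambda(y,y')
=\frac{2(n-1)}{n^2}\sum_{y\in\gamma}\eta(y).
\]
By Lemmas~\ref{lem:minimal} and~\ref{lem:heights}, it follows that
\begin{equation}\label{eq:total}
\E^*\sum_Qw(Q)\pi_\gamma(Q)=2\,\E^*\big[(1-1/n)\eta(x)\big]=S+O(\psi S).
\end{equation}

Now expand the square in $V_0$. Using $\E^*\mu_\gamma(Q)=\E^*\one_Q(x)\ge(1-6\psi)\mu(Q)$ and $\E^*1\le1$, we get
\[
V_0\le\E^*\sum_{Q\text{ large}}w(Q)\pi_\gamma(Q)+\E^*\frac{b(x)}{n}-2(1-6\psi)S_0+S_0.
\]
The second term is at most $4\psi JS_0$, by Lemma~\ref{lem:minimal}. Adding $V_1$ and applying \eqref{eq:total} and \eqref{eq:S0}, we conclude that
\[
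V_0+V_1\le S-S_0+O(\psi JS)\le S_1+O(\psi JS).\qedhere
\]
\end{proof}

\subsection{Recovering the valuation of the radius}

Fix a pin $a$ and a place $v$. For $i=1,2$, let
\[
f_i(x)=v(z_i(x)-z_i(a))-m_{v,i}+\rho_{v,i}(a).
\]
The sets $\{f_i\ge s\}$, for $s=1,2,\dots$, are exactly the light balls at $(v,i)$ that contain $a$. Give these cells the sign $\epsilon_Q=1$. The non-empty sets $\{f_i\le-s\}$, for $s=1,2,\dots$, are exactly the outer cells at $(v,i)$ that do not contain $a$. Give these cells the sign $\epsilon_Q=-1$. Let $\mathcal P_v(a)$ be the family of all these signed cells, for both values of $i$.

Let $\gamma$ be a circle centred at $a$. By \eqref{eq:alpha}, we have $f_1+f_2=\alpha_v(\gamma)$ at every point of $\gamma$. So for any three points of $\gamma$, the median of $f_1$ and the median of $f_2$ add up to $\alpha_v(\gamma)$.

Choose the three points independently according to $\mu_\gamma$. An event of probability $s$ occurs for at least two of them with probability
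\[
\Psi(s)=3s^2-2s^3.
\]
Taking the expectation of the two medians gives the identity
\begin{equation}\label{eq:median}
\alpha_v(\gamma)=\sum_{Q\in\mathcal P_v(a)}\epsilon_Q\Psi(\mu_\gamma(Q)).
\end{equation}
We use the median because $\Psi$, unlike a linear function, vanishes to second order at $0$. For $s,t\in[0,1]$,
\begin{equation}\label{eq:Psi}
0\le\Psi(s)\le3s^2,\qquad|\Psi(s)-\Psi(t)|\le6t|s-t|+6(s-t)^2.
\end{equation}

Replacing $\mu_\gamma$ by $\mu$ in \eqref{eq:median}, and keeping only the large cells, we define
\[
M_v(a)=\sum_{\substack{Q\in\mathcal P_v(a)\\ Q\text{ large}}}\epsilon_Q\Psi(\mu(Q)).
\]
This depends only on $v$ and $a$, and it satisfies $\sum_v\deg v\,|M_v(a)|\le3S_0$.

\begin{lem}\label{lem:close}
We have
\[
\E^*\sum_v\deg v\,|\alpha_v(a,x)-M_v(a)|\ll\sqrt{SR}+R.
\]
\end{lem}

\begin{proof}
Subtract $M_v(a)$ from \eqref{eq:median}. By \eqref{eq:Psi} and Cauchy--Schwarz, the large cells contribute at most $6\sqrt{S_0V_0}+6V_0$.

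A small cell contributes at most $3\mu_\gamma(Q)^2=3\pi_\gamma(Q)+3\mu_\gamma(Q)/n$. The first terms sum to at most $3V_1$. For the second terms, note that at most $\lambda_v(a,x)+\rho_v(x)$ cells of $\mathcal P_v(a)$ contain $x$. Their sum is therefore at most
\[
3\,\E^*\frac{\Lambda(a,x)+h(x)}{n}\ll\psi S,
\]
by \eqref{eq:additive} and Lemmas~\ref{lem:minimal} and~\ref{lem:heights}. Now apply Lemma~\ref{lem:variance} and \eqref{eq:S0}.
\end{proof}

\subsection{Positivity}

For all pairs $(a,x)\in A^2$, define
\[
\beta_v(a,x)=\lambda_v^{\rm l}(a,x)-\rho_v(x)-M_v(a).
\]
On flags we have $\beta_v=\alpha_v-M_v-\lambda_v^{\rm s}$. For the remaining pairs we use the bound
\[
\sum_v\deg v\,|\beta_v(a,x)|\le b(a)+h(x)+3S_0.
\]
By Lemmas~\ref{lem:minimal} and~\ref{lem:heights}, these pairs contribute $O(\psi JS)$ to the average over $A^2$. Hence Lemma~\ref{lem:close} gives
\begin{equation}\label{eq:betaup}
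\sum_v\deg v\cdot\E|\beta_v|\ll\sqrt{SR}+R.
\end{equation}

To bound the same sum from below, fix $v$ and $i$. Let $T$ range over the cells of depth $1$ at $(v,i)$, which partition $A$. Put $g_T=\one_T-\mu(T)$ and
\[
\Theta(a,x)=\sum_Tg_T(a)g_T(x).
\]
If $a\in T_a$ and $x\in T_x$, then
\[
\Theta(a,x)=\one[T_a=T_x]-\mu(T_a)-\mu(T_x)+\sum_T\mu(T)^2,
\]
so $|\Theta|\le2$.

Each $g_T$ has mean zero, so $\Theta$ is orthogonal to every function of $a$ alone or of $x$ alone. Therefore
\[
\E[\beta_v\Theta]=\E[\lambda_v^{\rm l}\Theta]=\sum_Q\sum_T\big(\E[\one_Qg_T]\big)^2,
\]
where $Q$ runs over the large cells at $v$ in both coordinates.

All terms are non-negative. Each cell $Q$ at $(v,i)$ lies inside some $T$, and for this $T$,
\[
\E[\one_Qg_T]=\mu(Q)(1-\mu(T))\ge\mu(Q)/2.
\]
Thus
\[
\E|\beta_v|\ge\frac18\sum_{Q\text{ large at }(v,i)}\mu(Q)^2.
\]
Averaging over $i$ and summing over $v$, we obtain $\sum_v\deg v\cdot\E|\beta_v|\ge S_0/16$.

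Combining this with \eqref{eq:S0} and \eqref{eq:betaup} gives
\[
S\le S_0+S_1\ll\sqrt{SR}+R.
\]
Hence $S\ll R=S_1+\psi JS$. Since $\psi J\le1/C_0$, the last term can be absorbed when $C_0$ is large. This proves $S_1\gg S$, and completes the proofs of all three theorems. \qed

\end{document}
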